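\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsfonts,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ce}{\mathcal{E}}
\newcommand{\Cf}{\mathcal{F}}
\newcommand{\Cg}{\mathcal{G}}
\newcommand{\Ch}{\mathcal{H}}
\newcommand{\Ci}{\mathcal{I}}
\newcommand{\Cn}{\mathcal{N}}
\newcommand{\Ct}{\mathcal{T}}
\newcommand{\Cv}{\mathcal{V}}
\newcommand{\Cw}{\mathcal{W}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\length}{length}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

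\title{On slope inequalities for Hodge bundles and conductors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{slope inequality, Hodge bundles, Griffiths height, conductor, canonically polarized manifolds}

\begin{abstract}
In a family of curves of genus at least two, the relative canonical volume bounds the degree of the Hodge bundle and the number of singular fibers, uniformly in the genus. We extend this to canonically polarized manifolds of every dimension. The relative canonical volume bounds the degrees of all Hodge bundles, the Artin conductor and the number of places of bad reduction, with an explicit constant that depends only on the dimension.
\end{abstract}
\maketitle

\section{Introduction}
The ground field is $\mathbb{C}$. A \emph{fibration} $f:X\to C$ is a surjective morphism with connected fibers from a smooth projective variety to a smooth projective curve. We write $n\geq 1$ for its relative dimension, $X_\eta$ for its generic fiber and $F$ for a general fiber.

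We attach three kinds of invariants to $X_\eta$. Choose a finite cover $\pi:C'\to C$ over which $X_\eta$ has a semistable model $f':X'\to C'$, and let $\Omega^p_{f'}$ be the sheaf of relative logarithmic $p$-forms. For $b\in C$, let $T_b$ be the local monodromy on the total cohomology $H^*(F,\mathbb{C})$. The \emph{Hodge degrees} and the \emph{Artin conductor} of $f$ are
\[
d^{p,q}(f):=\frac{\deg R^qf'_*\Omega^p_{f'}}{\deg\pi},\qquad a(f):=\sum_{b\in C}\rk(T_b-1).
\]
When $K_F$ is ample, we say that $X_\eta$ has \emph{good reduction} at $b$ if it has a smooth projective model over $\Oo_{C,b}$ with relatively ample canonical divisor. We let $s(f)$ be the number of points of $C$ at which this fails.

\begin{thm}\label{main}
Put $c_n:=(n+2)^{8(n+1)}$. If $f:X\to C$ is a fibration of relative dimension $n$ and $K_F$ is ample, then
\begin{enumerate}
\item $\sum_{p,q}|d^{p,q}(f)|\leq c_n\vol(K_{X/C})$,
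\item $a(f)\leq c_n\vol(K_{X/C})$, and
\item $s(f)\leq c_n\vol(K_{X/C})$.
\end{enumerate}
\end{thm}

Nothing is assumed about the singular fibers. The constant in (2) and (3) cannot be smaller than $(n+2)^n$ (Remark \ref{sharp}), so the logarithm of the best constant has order $n\log n$. Theorem \ref{main} solves the following problem.

\begin{prob}\label{problem}
For families of canonically polarized manifolds of dimension $n$, bound the Hodge degrees and the amount of degeneration linearly in $\vol(K_{X/C})$, independently of $K_F^n$ and of the base curve.
\end{prob}

For $n=1$ the answer is classical. The slope inequality \cite{Xia87,CH88} and Noether's formula show that a relatively minimal fibration has $\deg f_*\omega_{X/C}\leq K_{X/C}^2/2$ and at most $5K_{X/C}^2$ singular fibers. In higher dimension, Problem \ref{problem} combines two questions that have been studied separately. The first is the search for slope inequalities, see \cite{BS14}. They are known for $f_*\omega_{X/C}$ and for pluricanonical direct images \cite{HZ18,CTV23}. For $\chi_f:=\sum_q(-1)^q\deg R^qf_*\omega_{X/C}$ they are known for fibered threefolds \cite{Ohn92} and for fibrations of maximal Albanese dimension \cite{HZ22}. The second is the comparison of heights. The Griffiths height $\sum_p p\,d^{p,k-p}(f)$ is the function field analogue of Kato's height of the motive $H^k(X_\eta)$ \cite{Kat14}. Mordant \cite{Mor25} asked how it compares with the GIT height of a hypersurface, and Park \cite{Par26} proved the sharp upper bound in that case.

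For a stable family, $\vol(K_{X/C})$ is the degree of the CM line bundle. Up to normalization, this is the function field form of Odaka's modular height \cite{Oda15}. Thus (1), applied to a semistable model, bounds the Griffiths height by the modular height for every canonically polarized manifold. The ampleness of the CM line bundle \cite{PX17} allows comparisons on one moduli space at a time, but it does not control the constants as $K_F^n$ grows. We know of no earlier bound of the form (1), (2) or (3) for $n\geq 2$.

Our method is to compare logarithmic forms with the forms generated by the differentials of projective coordinates. After a Nash blow-up, the latter form a vector bundle with a nef twist. Du and Sun \cite{DS17} used the Gauss map in a similar way to bound the Chern numbers of a single manifold. We show that the cohomology of this bundle gives lattices in the Hodge bundles whose degrees are bounded from below, and that the monodromy forces these lattices to have large colength.

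This comparison works for any polarization, and (1) and (2) are special cases of the next result.

\begin{thm}\label{polarized}
Let $f:X\to C$ be a fibration of relative dimension $n$ and $L$ a divisor on $X$. Suppose that $\Ce\subset f_*\Oo_X(L)$ is a subsheaf which is a nef vector bundle, and that the linear system $\Ce_\eta$ is very ample on $X_\eta$. Then
\[
\max\Big\{\sum_{p,q}|d^{p,q}(f)|,\ a(f)\Big\}\leq (2n+3)^{2n+2}\vol\big(K_{X/C}+(2n+1)L\big).
\]
\end{thm}

For the sheaves $R^qf_*\omega_{X/C}$, which are birational invariants, it is enough that $K_F$ be big.

\begin{thm}\label{general type}
For each $n$ there is a constant $c'_n$ such that every fibration $f:X\to C$ of relative dimension $n$ with $F$ of general type satisfies
\[
|\chi_f|\leq \sum_q\deg R^qf_*\omega_{X/C}\leq c'_n\vol(K_{X/C}).
\]
\end{thm}

\section{Preliminaries}
\textbf{Notation and conventions}.
The volume of a divisor $D$ on $X$ is $\limsup_k (n+1)!\,h^0(kD)/k^{n+1}$. It equals $D^{n+1}$ if $D$ is nef, and it does not decrease when a pseudo-effective divisor is added to $D$. For any divisor $B$, the number $\vol(K_{X/C}+B)$ is unchanged if we replace $X$ by a higher smooth model and $B$ by its pullback. We often omit pullbacks of divisors from the notation. Projective bundles and Grassmannians parametrize quotients. The degree of a coherent sheaf on a curve includes the length of its torsion.

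For a vector bundle $\Cv$ on $C$ and $t\in\mathbb{R}$, let $\Cv^t$ be the largest step of the Harder--Narasimhan filtration all of whose slopes are at least $t$. Put
\[
\deg_+\Cv:=\int_0^\infty\rk\Cv^t\,dt.
\]
The bundle $\Cv$ is nef if and only if $\Cv^0=\Cv$, and then $\deg_+\Cv=\deg\Cv$. The smallest slope is additive under tensor products. See \cite[Section 6.4]{Laz04} for these facts.

\begin{defn}
Let $f:X\to C$ be a fibration. A vector bundle on $X$ is \emph{nef-generated} if it is a quotient of $f^*\Ce$ for a nef vector bundle $\Ce$ on $C$.
\end{defn}

Nef-generated bundles are nef. Their tensor products and exterior powers are again nef-generated.

We now collect the known results that the proofs rely on.

\begin{thm}[{\cite{Kaw82,Vie83,Kol86}}]\label{semipositivity}
For a fibration $f:X\to C$, the sheaves $f_*\Oo_X(mK_{X/C})$ for $m\geq 1$ and $R^qf_*\omega_{X/C}$ for $q\geq 0$ are nef vector bundles.
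\end{thm}

\begin{thm}[{\cite{AS95}}]\label{very ample}
Put $m:=\frac12(n+1)(n^2+n+4)+2$. If $F$ is a smooth projective variety of dimension $n$ and $K_F$ is ample, then $mK_F$ is very ample.
\end{thm}

Indeed, $B:=\frac12(n^2+n+4)K_F$ is base point free by \cite{AS95}. By Kodaira vanishing, $2K_F+nB$ is $0$-regular with respect to $B$. So $2K_F+(n+1)B$ is very ample \cite[Example 1.8.22]{Laz04}.

\begin{thm}[{\cite{HM06,Tak06}}]\label{birational}
For each $n$ there is a positive integer $m'$ such that $|m'K_F|$ defines a birational map for every smooth projective variety $F$ of general type and dimension $n$.
\end{thm}

By semistable reduction \cite{KKMS73}, for every fibration $f$ there are a finite cover $\pi:C'\to C$, a fibration $f':X'\to C'$ whose fibers are reduced snc divisors, and a morphism $g:X'\to X$ over $\pi$ which identifies the generic fiber of $f'$ with the base change of $X_\eta$. Put
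\[
\Ch^{p,q}:=R^qf'_*\Omega^p_{f'},\qquad \Ch:=\bigoplus_{p,q}\Ch^{p,q}.
\]
Let $b'\in C'$ lie over $b\in C$. Choose local analytic coordinates in which $\pi$ is $t=u^e$, and let $Y:=f'^{-1}(b')$. Near $Y$ there are exact sequences of vector bundles
\begin{equation}\label{log sequence}
0\to\Omega^{p-1}_{f'}\xrightarrow{\ \frac{du}{u}\wedge\ }\Omega^p_{X'}(\log Y)\to\Omega^p_{f'}\to 0.
\end{equation}
Write $T_b=T_se^N$ with $T_s$ semisimple, $N$ nilpotent and $T_sN=NT_s$. Give $V:=H^*(F,\mathbb{C})$ its limit Hodge filtration, and let $\Gr V$ be the associated graded space.

\begin{thm}[{\cite{Sch73,Ste76}, see also \cite[Chapter 11]{PS08}}]\label{limit}
With this notation, the following hold.
\begin{enumerate}
\item The sheaf $\Ch^{p,q}$ is locally free and commutes with base change. It is the $p$-th graded piece, for the Hodge filtration, of Deligne's canonical extension of the Gauss--Manin bundle in degree $p+q$. In particular the numbers $d^{p,q}(f)$ depend only on $X_\eta$, and their sum is zero.
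\item The fiber of $\Ch$ at $b'$ is $\Gr V=\bigoplus_{p,q} H^q(Y,\Omega^p_{f'}|_Y)$. The action of the deck group $\mu_e$ over the punctured disc extends to $\Ch$. The operator $T_s$ preserves the limit Hodge filtration, and a suitable generator of $\mu_e$ acts on $\Gr V$ as $T_s$.
\item The operator $N$ is a morphism of mixed Hodge structures of type $(-1,-1)$, so it is strict for the Hodge filtration. The induced map
\[
\Gr N:H^q(Y,\Omega^p_{f'}|_Y)\to H^{q+1}(Y,\Omega^{p-1}_{f'}|_Y)
\]
is a non-zero multiple of the connecting map of the restriction of \eqref{log sequence} to $Y$.
\end{enumerate}
\end{thm}

The next lemma is well known, see \cite{Vie83,Mou97}. We include a proof in the form that we need.

\begin{lemma}\label{adjoint}
Let $f:X\to C$ be a fibration and $B$ a nef divisor with $B|_F$ big. Let $\Cg$ be a nef vector bundle of rank $r\geq 1$ on $X$ with $\det\Cg=\Oo_X(G)$, and let $0\leq p\leq r$. Then the sheaf
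\[
\omega_{X/C}\otimes\textstyle\bigwedge^p\Cg\otimes\Oo_X(pG+B)
\]
has no higher direct images under $f$, and its direct image is nef.
\end{lemma}
\begin{proof}
Suppose first that $p=0$, and put $\Cv:=f_*\Oo_X(K_{X/C}+B)$. The higher direct images vanish by the relative Kawamata--Viehweg theorem. If $P$ is an ample line bundle on $C$, then $B+f^*P$ is nef and big, so $H^1(C,\omega_C\otimes\Cv\otimes P)=0$. Since $H^1(C,\omega_C)\neq 0$, the line bundle $P^{-1}$ is not a quotient of $\Cv$. Thus every quotient line bundle of $\Cv$ has non-negative degree.

Let $\tau:\tilde C\to C$ be a finite cover by a smooth curve, and let $\tilde f:\tilde X\to\tilde C$ be a resolution of $X\times_C\tilde C$. The trace map gives a morphism $\tilde f_*\Oo_{\tilde X}(K_{\tilde X/\tilde C}+B)\to\tau^*\Cv$ which is generically an isomorphism. By the previous paragraph applied to $\tilde f$, every quotient line bundle of $\tau^*\Cv$ has non-negative degree. Hence $\Cv$ is nef.

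For general $p$, let $W$ be the $p$-fold fiber product of $\mathbb{P}(\Cg)$ over $X$, and let $\xi$ be the sum of the $p$ tautological classes. Then $\xi$ is nef, $\xi$ is ample over $X$, and $K_{W/X}=-r\xi+pG$. The divisor $B_W:=(r+1)\xi+B$ is nef, and it is big on a general fiber of $W\to C$. The derived direct image of $\Oo_W(K_{W/C}+B_W)$ on $X$ is $\omega_{X/C}\otimes\Cg^{\otimes p}(pG+B)$. Since $\bigwedge^p\Cg$ is a direct summand of $\Cg^{\otimes p}$, the result follows from the case $p=0$ for $W\to C$.
\end{proof}

\section{Degrees of direct images}
This section bounds the degree of a higher direct image by a volume. We begin with direct images of line bundles, following the method of Xiao \cite{Xia87}. Closely related inequalities appear in \cite{HZ22,CTV23}.

\begin{lemma}\label{xiao}
Let $f:X\to C$ be a fibration of relative dimension $n$. Let $A$ be a nef divisor such that $A|_F$ is base point free and big. Then for every divisor $B$ on $X$,
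\[
\deg_+f_*\Oo_X(B)\leq\frac{\vol(B+A)}{n+1}.
\]
\end{lemma}
\begin{proof}
Put $\Cv:=f_*\Oo_X(B)$ and let $t_1>\dots>t_l$ be its positive slopes. We may assume that $l\geq 1$. Put $t_{l+1}:=0$ and $r_i:=\rk\Cv^{t_i}$, so that $\deg_+\Cv=\sum_i r_i(t_i-t_{i+1})$. After replacing $X$ by a higher model, the image of $f^*\Cv^{t_i}\to\Oo_X(B)$ is a line bundle $\Oo_X(M_i)$. Then $M_1\leq\dots\leq M_l\leq B$, and each $M_i-t_iF$ is nef.

The divisor $(M_i+A)|_F$ is base point free and big, and
\[
h^0(F,M_i+A)\geq h^0(F,M_i)+h^0(F,A)-1\geq r_i+n.
\]
A non-degenerate $n$-fold in $\mathbb{P}^k$ has degree at least $k-n+1$. Therefore $(M_i+A)^n\cdot F\geq r_i$.

The $\mathbb{Q}$-divisors $P_i:=M_i+A-t_iF$ and $P'_i:=M_i+A-t_{i+1}F$ are nef, so
\[
\vol(P_i')\geq\vol(P_i)+(n+1)r_i(t_i-t_{i+1}).
\]
We have $P'_i\leq P_{i+1}$ for $i<l$, and $P'_l\leq B+A$. Summing over $i$ proves the lemma.
\end{proof}

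\begin{lemma}\label{wedge}
Let $\Cg$ be a nef-generated bundle of rank $r$ on $X$ with $\det\Cg=\Oo_X(G)$. Then for every divisor $B$ and $0\leq p\leq r$,
\[
\deg_+f_*\big({\textstyle\bigwedge^p}\Cg\otimes\Oo_X(B)\big)\leq\binom rp\deg_+f_*\Oo_X(G+B).
\]
\end{lemma}
\begin{proof}
Call the two direct images $\Cv$ and $\Cw$. Choose a surjection $f^*\Ct\to\bigwedge^{r-p}\Cg$ with $\Ct$ nef. The wedge product gives a map $\Cv\otimes\Ct\to\Cw$. All slopes of $\Cv^t\otimes\Ct$ are at least $t$, so this map sends $\Cv^t\otimes\Ct$ into $\Cw^t$.

Choose $\binom rp$ elements of $\Ct_\eta$ whose images form a basis of $\bigwedge^{r-p}\Cg$ at the generic point of $X$. The wedge pairing is perfect, so multiplication by these elements embeds $\Cv^t_\eta$ in a sum of $\binom rp$ copies of $\Cw^t_\eta$. Thus $\rk\Cv^t\leq\binom rp\rk\Cw^t$. Now integrate over $t\geq 0$.
\end{proof}

We pass to higher direct images with a Koszul complex. A nef bundle need not have any sections, so we first reduce to positive characteristic and pull back by Frobenius. This is a standard device, which is used for slope inequalities in \cite{HZ18}.

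\begin{prop}\label{koszul}
Let $f:X\to C$ be a fibration of relative dimension $n$, let $\Oo_X(H)$ be a nef-generated line bundle, and let $\Cf$ be a vector bundle on $X$. Suppose that for $1\leq j\leq n+2$,
\begin{itemize}
\item $R^if_*\Cf(jH)=0$ for all $i>0$, and
\item $\Cv_j:=f_*\Cf(jH)$ is nef.
\end{itemize}
Then $\deg R^qf_*\Cf\leq\binom{n+2}{q+1}\deg\Cv_{q+1}$ for $0\leq q\leq n$.
\end{prop}
\begin{proof}
Choose a surjection $f^*\Ce\to\Oo_X(H)$ with $\Ce$ nef, and fix a rational number $\epsilon>0$. The twists of $\Ce$ and of the $\Cv_j$ by a $\mathbb{Q}$-divisor of degree $\epsilon$ are ample. Spread out all the data over a finitely generated subring of $\mathbb{C}$, and specialize to a geometric point over a general closed point. Ampleness is an open condition. By generic flatness, the finitely many sheaves $R^if_*\Cf(jH)$ with $0\leq j\leq n+2$ commute with this specialization and keep their ranks and degrees. So we may work over an algebraically closed field of positive characteristic, where the vanishing hypothesis and the ampleness of the twists still hold.

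Let $\phi:\tilde C\to C$ be an iterated Frobenius morphism, of degree $Q$. Every quotient bundle of $\phi^*\Ce$ or of $\phi^*\Cv_j$ has slope at least $-\epsilon Q$. Let $\gamma$ be the genus of $C$, which is also the genus of $\tilde C$, and let $P$ be a line bundle of degree $\lceil\epsilon Q\rceil+2\gamma$ on $\tilde C$. Every quotient bundle of $\phi^*\Ce\otimes P$ has slope at least $2\gamma$, so $\phi^*\Ce\otimes P$ is globally generated.

Put $\tilde X:=X\times_C\tilde C$, and let $\tilde\Cf$ be the pullback of $\Cf$. The line bundle $\Oo(\tilde H):=\Oo(H)\otimes P$ on $\tilde X$ is globally generated. Since $\dim\tilde X=n+1$, it has $n+2$ sections with no common zero. Their Koszul complex is an exact sequence
\[
0\to\tilde\Cf\to\tilde\Cf(\tilde H)^{\oplus\binom{n+2}{1}}\to\tilde\Cf(2\tilde H)^{\oplus\binom{n+2}{2}}\to\dots\to\tilde\Cf((n+2)\tilde H)\to 0.
\]
By flat base change, the terms after $\tilde\Cf$ have no higher direct images on $\tilde C$. Hence $\phi^*R^qf_*\Cf$ is the $q$-th cohomology sheaf of a complex $(\Cc^\bullet,\partial)$ with
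\[
\Cc^i=\big(\phi^*\Cv_{i+1}\otimes P^{\otimes(i+1)}\big)^{\oplus\binom{n+2}{i+1}},\qquad 0\leq i\leq n+1.
\]
The image of $\partial^i$ is a locally free quotient of $\Cc^i$, so its degree is at least $-\epsilon Q\rk\Cc^i$. It follows that
\begin{align*}
Q\deg R^qf_*\Cf&=\deg\Cc^q-\deg\im\partial^{q-1}-\deg\im\partial^q\\
&\leq Q\binom{n+2}{q+1}\deg\Cv_{q+1}+(q+1)\rk\Cc^q\cdot\deg P+\epsilon Q\,(\rk\Cc^{q-1}+\rk\Cc^q).
\end{align*}
The ranks depend on neither $Q$ nor $\epsilon$. Divide by $Q$, let $Q\to\infty$, and then let $\epsilon\to0$.
\end{proof}

\section{The Nash bundle}\label{nash section}
In this section and the next one, $f$, $L$ and $\Ce$ are as in Theorem \ref{polarized}, and
\[
\Theta:=K_{X/C}+(2n+1)L.
\]
We may replace $X$ by a higher smooth model with the same generic fiber. This changes none of the numbers in that theorem.

After such a replacement, the image of $f^*\Ce\to\Oo_X(L)$ is a line bundle $\Oo_X(A)$, and $L-A$ is effective and vertical. Consider the Wronskian map
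\[
w:f^*{\textstyle\bigwedge^2}\Ce\to\Omega^1_{X/C}(2A),\qquad\sigma\wedge\tau\mapsto\sigma\,d\tau-\tau\,d\sigma.
\]
It is surjective on $X_\eta$, because $\Ce_\eta$ is very ample. So it defines a morphism from $X_\eta$ to the Grassmannian $\mathrm{Grass}_C(\bigwedge^2\Ce,n)$ of rank $n$ quotients. After a second replacement, this morphism extends to $X$.

\begin{defn}
Let $\Cg$ be the pullback to $X$ of the universal quotient bundle, and write $\det\Cg=\Oo_X(G)$. The \emph{Nash bundle} is $\Cn:=\Cg(-2A)$. We put
\[
\Ci^{p,q}:=\big(R^qf_*{\textstyle\bigwedge^p}\Cn\big)/\text{torsion}.
\]
\end{defn}

The bundles $\Oo_X(A)$, $\Cg$ and $\Oo_X(G)$ are nef-generated, and $\Cn|_{X_\eta}=\Omega^1_{X_\eta}$. Compose $\bigwedge^nw$ with the natural map $\Omega^n_{X/C}(2nA)\to\omega_{X/C}(2nA)$. The composite factors through $\Oo_X(G)$, because it does so on $X_\eta$ and its target is torsion free. So there is an effective vertical divisor $R$ with
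\begin{equation}\label{ramification}
G+R\sim K_{X/C}+2nA.
\end{equation}
In particular, $\Theta-(G+A)$ is pseudo-effective.

\begin{thm}\label{lattice degree}
We have
\[
\sum_{p,q}\max\{0,-\deg\Ci^{p,q}\}\leq\tfrac12(2n+3)^{2n+2}\vol(\Theta).
\]
\end{thm}
\begin{proof}
Fix $0\leq p,q\leq n$. Put $H:=(n+1)(G+A)$ and
\[
\Cf:=\omega_{X/C}\otimes\big({\textstyle\bigwedge^p}\Cn\big)^\vee\cong\omega_{X/C}\otimes{\textstyle\bigwedge^{n-p}}\Cg\otimes\Oo_X(2pA-G).
\]
By relative duality, the dual of $\Ci^{p,q}$ is the quotient of $R^{n-q}f_*\Cf$ by its torsion. Hence
\begin{equation}\label{duality}
-\deg\Ci^{p,q}\leq\deg R^{n-q}f_*\Cf.
\end{equation}

For $j\geq 1$ we have $\Cf(jH)\cong\omega_{X/C}\otimes\bigwedge^{n-p}\Cg\otimes\Oo_X((n-p)G+B_j)$, where
\[
B_j:=\big((n+1)(j-1)+p\big)G+\big((n+1)j+2p\big)A.
\]
This divisor is nef, and it is big on $F$. By Lemma \ref{adjoint}, $\Cf(jH)$ has no higher direct images and $\Cv_j:=f_*\Cf(jH)$ is nef. Lemmas \ref{wedge} and \ref{xiao} give
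\begin{align*}
\deg\Cv_j&\leq\binom np\deg_+f_*\Oo_X(K_{X/C}+2pA+jH)\\
&\leq\frac1{n+1}\binom np\vol\big(K_{X/C}+(2p+1)A+jH\big)\\
&\leq\frac1{n+1}\binom np\big((n+1)j+1\big)^{n+1}\vol(\Theta).
\end{align*}
The last step holds because $\Theta-K_{X/C}-(2p+1)A$ and $(n+1)\Theta-H$ are pseudo-effective.

Take $j=n-q+1\leq n+1$. By \eqref{duality} and Proposition \ref{koszul},
\[
-\deg\Ci^{p,q}\leq\binom{n+2}{n-q+1}\binom np\frac{(n^2+2n+2)^{n+1}}{n+1}\vol(\Theta).
\]
The products of binomial coefficients sum over $p,q$ to at most $4^{n+1}$. The theorem follows from $4(n^2+2n+2)\leq(2n+3)^2$ and $n+1\geq 2$.
\end{proof}

\section{Monodromy and the conductor}
Choose $\pi:C'\to C$, $f':X'\to C'$ and $g:X'\to X$ as in Theorem \ref{limit}. The pullback of $w$ induces a map $g^*\Cn\to\Omega^1_{f'}$, because $\Omega^1_{f'}$ is torsion free. This map is an isomorphism on the generic fiber. Taking exterior powers and direct images, and using that $\Ch^{p,q}$ is locally free, we get inclusions of bundles of equal rank
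\begin{equation}\label{inclusion}
\pi^*\Ci^{p,q}\subset\Ch^{p,q}.
\end{equation}
Put $\Ci:=\bigoplus_{p,q}\Ci^{p,q}$. We fix $b'\in C'$ over $b\in C$ and use the local notation of Theorem \ref{limit}.

\begin{lemma}\label{splitting}
The image of $\pi^*\Ci$ in the fiber $\Gr V$ of $\Ch$ at $b'$ lies in the kernel of $\Gr N$.
\end{lemma}
\begin{proof}
Choose a basis $\sigma_0,\dots,\sigma_r$ of $\Ce$ near $b$, and view its members as sections of $\Oo_{X'}(A)$ near $Y$. Let $\mathcal{S}$ be the pullback to $X'$ of $(f^*\bigwedge^2\Ce)(-2A)$. Using absolute differentials, define an $\Oo_{X'}$-linear map
\[
\tilde w:\mathcal{S}\to\Omega^1_{X'}\subset\Omega^1_{X'}(\log Y),\qquad\sigma_i\wedge\sigma_j\mapsto\sigma_i\,d\sigma_j-\sigma_j\,d\sigma_i.
\]
It lifts the composite $\mathcal{S}\to g^*\Cn\to\Omega^1_{f'}$.

Let $\rho$ be a local section of the kernel of $\mathcal{S}\to g^*\Cn$. By \eqref{log sequence}, $\tilde w(\rho)=c\,du/u$ for a regular function $c$. The form $\tilde w(\rho)$ has no poles, while $du/u$ has residue one along every component of $Y$. So $c$ vanishes on every component of $Y$. As $Y$ is reduced, $\tilde w(\rho)$ restricts to zero in $\Omega^1_{X'}(\log Y)|_Y$.

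Therefore $g^*\Cn|_Y\to\Omega^1_{f'}|_Y$ factors through $\Omega^1_{X'}(\log Y)|_Y$. Taking exterior powers, $\bigwedge^pg^*\Cn|_Y\to\Omega^p_{f'}|_Y$ factors through $\Omega^p_{X'}(\log Y)|_Y$. The value at $b'$ of a section of $\pi^*\Ci^{p,q}$ comes from $H^q(Y,\bigwedge^pg^*\Cn|_Y)$, so the connecting map of the restriction of \eqref{log sequence} kills it. We conclude by Theorem \ref{limit}(3).
\end{proof}

\begin{thm}\label{conductor}
We have $a(f)\leq-2\deg\Ci$.
\end{thm}
\begin{proof}
Let $\ell_{b'}$ be the length of $\Ch/\pi^*\Ci$ at $b'$. We first prove that
\begin{equation}\label{local conductor}
\ell_{b'}\geq\frac e2\rk(T_b-1).
\end{equation}
Let $V_1\subset V$ be the fixed space of $T_s$. Then
\[
\rk(T_b-1)=\dim V/V_1+\rk(N|_{V_1}).
\]

Choose a local basis $v_i$ of $\Ch$ at $b'$ consisting of eigenvectors for $\mu_e$. The germs of invariant sections form a free $\mathbb{C}\{t\}$-module $\Ch^{\mu_e}$ with a basis $u^{k_i}v_i$, where $0\leq k_i<e$. Sections of $\Ci$ come from the $t$-disc, so they are invariant. Writing $\Ci_b$ for the analytic stalk, we get
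\[
\ell_{b'}=\sum_ik_i+e\cdot\length(\Ch^{\mu_e}/\Ci_b).
\]

The operator $T_s$ is real and has finite order, so its eigenvalues, counted with multiplicity, are stable under inversion. By Theorem \ref{limit}(2), the non-zero $k_i$ are therefore stable under $k\mapsto e-k$, and there are $\dim V/V_1$ of them. Hence $\sum_i k_i=\frac e2\dim V/V_1$.

Evaluation at $b'$ maps $\Ch^{\mu_e}$ onto $\Gr V_1$. By Lemma \ref{splitting}, it maps $\Ci_b$ into the kernel of $\Gr N$. So
\[
\length(\Ch^{\mu_e}/\Ci_b)\geq\rk(\Gr N|_{\Gr V_1})=\rk(N|_{V_1}).
\]
The equality holds because $N$ is strict and $V_1$ is a direct summand of $V$ compatible with $N$ and with the filtration. This proves \eqref{local conductor}.

Now sum \eqref{local conductor} over all $b'\in C'$. Since $\deg\Ch=0$, the left sides add up to $-\deg\pi\cdot\deg\Ci$. The right sides add up to $\frac12\deg\pi\cdot a(f)$.
\end{proof}

\section{Bad reduction}
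Bad reduction need not be visible in the monodromy, so it requires a separate argument. We show that it is detected by the failure of $A$ and $G$ to be proportional on a fiber. The local part of the proof is a relative version of Nobile's theorem, which says that the Nash blow-up of a singular variety is not an isomorphism \cite{Nob75}.

\begin{thm}\label{bad reduction}
Let $f:X\to C$ be a fibration of relative dimension $n$, and let $m$ be a positive integer such that $mK_F$ is very ample. Put $M:=2nm+1$. Then
\[
s(f)\leq(2mM)^{n+1}\vol(K_{X/C}).
\]
\end{thm}
\begin{proof}
By Theorem \ref{semipositivity}, we can apply the construction of Section \ref{nash section} to $L=mK_{X/C}$ and $\Ce=f_*\Oo_X(L)$. On the resulting model, $mK_{X/C}-A$ is effective and vertical.

Let $Z$ be the normalization of the image of $X$ in $\mathbb{P}(\Ce)\times_C\mathrm{Grass}_C(\bigwedge^2\Ce,n)$. The morphism $\nu:X\to Z$ is an isomorphism over a dense open subset of $C$. The divisor classes $A$, $G$ and the bundle $\Cn$ are pulled back from $Z$, where we give them the same names. The divisor $H:=MA+mG$ on $Z$ is nef, and it is ample over $C$.

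On the generic fiber we have $A\sim mK_{X_\eta}$ and $G\sim MK_{X_\eta}$. So $mG-MA$ is linearly equivalent to a vertical Cartier divisor $D=\sum_bD_b$, where $D_b$ is supported on the fiber $Z_b$. Put
\[
\delta_b:=-D_b^2\cdot H^{n-1}\in\mathbb{Z}.
\]
Then $\delta_b\geq0$, and $\delta_b=0$ only if $D_b$ is a rational multiple of $Z_b$. To see this, add fibers to $H$ to make it ample, which does not change $\delta_b$. Cut $Z$ by $n-1$ general members of a very ample multiple, and apply Zariski's lemma on a resolution of the resulting normal surface.

Since $A$ and $G$ are nef, $2mM\,A\cdot G\cdot H^{n-1}\leq H^{n+1}$. Hence the set $S_1:=\{b\mid\delta_b>0\}$ satisfies
\begin{equation}\label{S1}
\#S_1\leq\sum_b\delta_b=-D^2\cdot H^{n-1}=(4mM\,A\cdot G-H^2)\cdot H^{n-1}\leq H^{n+1}.
\end{equation}

\textbf{Claim}. Let $b\notin S_1$. Then $Z$ is smooth along $Z_b$, and $Z_b=e_bY_b$ for a smooth variety $Y_b$ and an integer $e_b\geq1$. Near $Z_b$, the natural map $\det\Cn\to\omega_{Z/C}$ has divisor $(e_b-1)Y_b$.

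We prove the claim below. If $b\notin S_1$, then $mG\equiv MA$ on $Z_b$. Thus $H\equiv 2MA$ on $Z_b$, and $A|_{Z_b}$ is ample. If moreover $e_b=1$, then $Z_b$ is smooth and
\[
K_{Z_b}\sim(G-2nA)|_{Z_b}\equiv\tfrac1mA|_{Z_b}
\]
is ample, so $X_\eta$ has good reduction at $b$. Therefore $s(f)\leq\#S_1+\#S_2$, where $S_2:=\{b\notin S_1\mid e_b\geq2\}$.

Let $b\in S_2$. Near the fiber $X_b$, the divisor $R$ of \eqref{ramification} is
\[
R=K_{X/Z}+(e_b-1)\nu^*Y_b\geq\tfrac12X_b.
\]
On $X$ we have
\[
2mMK_{X/C}-H\sim(M+2nm)(mK_{X/C}-A)+mR\geq\frac m2\sum_{b\in S_2}X_b.
\]
As $H$ is nef and $H^n\cdot F\geq1$, it follows that
\[
(2mM)^{n+1}\vol(K_{X/C})\geq\Big(H+\frac m2\,\#S_2\,F\Big)^{n+1}\geq H^{n+1}+\#S_2.
\]
Together with \eqref{S1}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of the claim]
Since $\delta_b=0$, the divisor $A|_{Z_b}$ is ample, so $Z_b\to\mathbb{P}(\Ce)$ is finite. Fix $z\in Z_b$ and a local coordinate $t$ at $b$. Trivialize $\Ce$ near $b$, and choose affine coordinates $x_1,\dots,x_r$ on projective space which vanish at the image of $z$.

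Over a punctured neighbourhood of $b$, the morphism $Z\to C$ is smooth and $\Cn=\Omega^1_{Z/C}$. By the definition of $\Cn$, the forms $dx_i$ and $x_i\,dx_j-x_j\,dx_i$ extend to sections which generate $\Cn$ near $z$. So the $dx_i$ alone generate it. If $y_1,\dots,y_n$ are general linear forms in the $x_i$, then
\begin{itemize}
\item $dy_1,\dots,dy_n$ is a basis of $\Cn$ near $z$, and
\item $z$ is an isolated point of $\{t=y_1=\dots=y_n=0\}$.
\end{itemize}
Thus $(y_1,\dots,y_n,t):(Z,z)\to(\mathbb{C}^{n+1},0)$ is a finite map of analytic germs, unramified outside $\{t=0\}$. The complement of $\{t=0\}$ in a polydisc has fundamental group $\mathbb{Z}$. Since $Z$ is normal, the germ $(Z,z)$ is therefore smooth, with coordinates $y_1,\dots,y_n,u$ such that $t=u^{e}$ for some $e\geq1$.

The integer $e$ is locally constant on the connected fiber $Z_b$, and we call it $e_b$. Finally,
\[
dy_1\wedge\dots\wedge dy_n\wedge dt=e_bu^{e_b-1}\,dy_1\wedge\dots\wedge dy_n\wedge du,
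\]
which gives the divisor of $\det\Cn\to\omega_{Z/C}$.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{polarized}]
By \eqref{inclusion} we have $d^{p,q}(f)\geq\deg\Ci^{p,q}$. The Hodge degrees sum to zero, so
\[
\sum_{p,q}|d^{p,q}(f)|=2\sum_{p,q}\max\{0,-d^{p,q}(f)\}\leq2\sum_{p,q}\max\{0,-\deg\Ci^{p,q}\}.
\]
By Theorem \ref{conductor}, the right side also bounds $a(f)$. Now apply Theorem \ref{lattice degree}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $m$ as in Theorem \ref{very ample}. Then $2m\leq(n+2)^3$ and $(2n+1)m+1\leq(n+2)^4$. By Theorem \ref{semipositivity}, Theorem \ref{polarized} applies to $L=mK_{X/C}$ and $\Ce=f_*\Oo_X(L)$. It gives (1) and (2) with the constant
\[
\Big((2n+3)^2\big((2n+1)m+1\big)\Big)^{n+1}\leq\big(4(n+2)^6\big)^{n+1}\leq c_n.
\]
Theorem \ref{bad reduction} gives (3), because $2m(2nm+1)\leq(n+2)^7$.
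\end{proof}

\begin{proof}[Proof of Theorem \ref{general type}]
The first inequality holds because each $R^qf_*\omega_{X/C}$ is nef. These sheaves do not change when we pass to a higher smooth model of $X$. Take $m'$ as in Theorem \ref{birational}. We may assume that the image of $f^*f_*\Oo_X(m'K_{X/C})\to\Oo_X(m'K_{X/C})$ is a line bundle $\Oo_X(A)$. It is nef-generated by Theorem \ref{semipositivity}, and $A|_F$ is base point free and big.

By Lemma \ref{adjoint} with $p=0$, Proposition \ref{koszul} applies to $\Cf=\omega_{X/C}$ and $H=A$. Combining it with Lemma \ref{xiao}, we get for $0\leq q\leq n$
\begin{align*}
\deg R^qf_*\omega_{X/C}&\leq\binom{n+2}{q+1}\deg f_*\Oo_X\big(K_{X/C}+(q+1)A\big)\\
&\leq\binom{n+2}{q+1}\vol\big(K_{X/C}+(q+2)A\big).
\end{align*}
Since $A\leq m'K_{X/C}$, we can take $c'_n=2^{n+2}\big((n+2)m'+1\big)^{n+1}$.
\end{proof}

\begin{rem}\label{sharp}
Let $X\subset\mathbb{P}^{n+1}\times\mathbb{P}^1$ be a general hypersurface of bidegree $(n+3,1)$, and let $f$ be the second projection. If $L$ is the hyperplane class of $\mathbb{P}^{n+1}$, then $K_{X/\mathbb{P}^1}=L+F$ is ample and
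\[
\vol(K_{X/\mathbb{P}^1})=1+(n+1)(n+3)=(n+2)^2.
\]
The fibration $f$ is a Lefschetz pencil with $(n+2)^{n+2}$ singular fibers. Its vanishing cycles are conjugate up to sign and span the non-zero primitive cohomology, so $\rk(T_b-1)=1$ at each singular fiber. Hence $a(f)=s(f)=(n+2)^n\vol(K_{X/\mathbb{P}^1})$.
\end{rem}

\begin{rem}
In Theorem \ref{main}(2) it is not enough to assume that $K_F$ is big. Let $S$ be a surface with $K_S$ ample, and let $X$ be the blow-up of $S\times C$ along a smooth curve which is finite and ramified over $C$. Then $\vol(K_{X/C})=0$, while the local monodromy at a branch point permutes the exceptional curves of $F$ non-trivially.
\end{rem}

\end{document}
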